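# Optimal dimension reduction in $O(d\log m)$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $m\le d$ we construct a random $m\times d$ matrix that can be applied to a vector in $O(d\log m)$ operations and satisfies the Gaussian distortion bound on every set, up to an absolute constant. This gives fast Johnson–Lindenstrauss transforms of optimal dimension for any number of points, and fast restricted isometries with the Gaussian number of rows for any sparsity. Earlier constructions with both properties required $\log(\text{number of points})$, or the sparsity, to be at most about $\sqrt d$. We also show that $O(d\log d)$ steps of Kac's walk, followed by a coordinate projection, satisfy the same bound. The proof combines a decoupling recursion of Plan and Vershynin with a new uncertainty principle for Kac's walk.

## 1. Introduction

Write $\|\cdot\|$ for the Euclidean norm. For bounded $X\subset\mathbb R^d$, put $\operatorname{rad}(X)=\sup_{x\in X}\|x\|$ and $w(X)=\mathbb E\sup_{x\in X}\langle g,x\rangle$, where $g\sim N(0,I_d)$. If $A$ is an $m\times d$ matrix with independent $N(0,1/m)$ entries, then for every $X$ and $p\ge0$,

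$$
\sup_{x\in X}\big|\|Ax\|-\|x\|\big|\le K\,\frac{w(X)+\sqrt p\,\operatorname{rad}(X)}{\sqrt m}\tag{G}
$$

with probability at least $1-2e^{-p}$, where $K$ is an absolute constant [Go, LMPV]. In particular, $m=O(\varepsilon^{-2}\log N)$ rows preserve all distances among $N$ points up to a factor $1\pm\varepsilon$. This is the Johnson–Lindenstrauss (JL) lemma. The dimension is optimal unless $\varepsilon$ is very small [LN].

Applying a Gaussian matrix takes order $md$ operations. The *fast JL problem*, which goes back to Ailon and Chazelle [AC], asks for the same dimension in $O(d\log d)$ operations per vector.

### Previous results

The following running times are known with $m=O(\varepsilon^{-2}\log N)$.

| Source | Time per vector | Restriction |
|---|---|---|
| Ailon–Chazelle [AC], refined in [FHL] | $d\log d+\varepsilon^{-2}\log^3N$ | |
| Ailon–Liberty [AL1] | $d\log m$ | $m\le d^{1/2-c}$ |
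| Kane–Nelson [KN] | $d\,\varepsilon^{-1}\log N$ | |
| Bamberger–Krahmer [BK] | $d\log m$ | $\log N\le\tilde O(\varepsilon^2\sqrt d)$ |
| Jain–Pillai–Sah–Sawhney–Smith [J+] | $d\log d+\min\{d\log N,\ \varepsilon^{-2}\log^2N\,(\log\log N)^2\log^3d\}$ | |

None gives $O(d\log d)$ once $\log N$ exceeds $\sqrt d$. For example, for constant $\varepsilon$ and $\log N=d^{0.9}$, the best of these bounds is $d^{1.8}$ up to logarithms. Fast matrices with the restricted isometry property (RIP) and the optimal number of rows meet the same barrier at sparsity $\sqrt d$ [AR, J+]. Beyond the barrier, time $O(d\log d)$ was known only with extra logarithmic factors in $m$ [AL2, KW, NPW].

For general subsets of the sphere and constant failure probability, Oymak, Recht and Soltanolkotabi [ORS] obtain $m=O(\varepsilon^{-2}w^2\log^4d)$, where $w=w(X)$. Sun and Xu [SX] recently replaced $\log^4d$ by $\log^4(e+w/\varepsilon)$.

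Ailon and Chazelle also proposed using Kac's walk. Let $\nu$ be a distribution of angles that is not supported on the multiples of $\pi/2$. At each step, independently, choose a uniformly random ordered pair $i\ne j$ and an angle $\theta\sim\nu$, and let $R_t$ be the rotation by $\theta$ in the oriented plane $(e_i,e_j)$. *Kac's walk* is
$$Q_t=R_t\cdots R_1 .$$
The classical walk has $\nu$ uniform.

The bound of [J+] above uses two such walks, each followed by a projection. Chiclana [Ch] improved the variant of that construction with angle $\pi/4$. For a single walk and a single projection, Pillai, Smith and Vaikuntanathan [PSV] obtain the optimal dimension after $O(d\log N\log(Nd)\log(d/\varepsilon))$ steps.

### New results

We count real arithmetic operations, and drawing a random index or sign has unit cost.

**Theorem 1.** Let $1\le m\le d$. The following hold with an absolute constant $K$.

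**(a)** There is a random $m\times d$ matrix $A$ that can be applied in $O(d\log 2m)$ operations and such that, for every bounded $X$ and $p\geq 0$, (G) holds with probability at least $1-2e^{-p}$.

**(b)** For $0<\beta\le1/2$, there is an explicit random $m\times d$ matrix that can be both sampled and applied in $O(d\log(m/\beta))$ operations, and for which (G) holds with probability at least $1-2e^{-p}-\beta$.

The matrix in (a) is built from $O(d)$ random signs and one fixed product of $O(m\log m)$ plane rotations. That product depends only on $m$, and a random choice works with high probability.

Standard estimates of $w(X)$ give the following. Whenever the stated $m$ exceeds $d$, use the identity.

**Corollary.** For all $\varepsilon,\delta\in(0,1/2)$, a random linear map computable in $O(d\log m)$ operations has distortion at most $1\pm\varepsilon$, with probability at least $1-\delta$, on:

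1. the pairwise distances of any given $N$ points, with $m=O(\varepsilon^{-2}\log(N/\delta))$;
2. all $s$-sparse vectors, with $m=O(\varepsilon^{-2}(s\log(ed/s)+\log(1/\delta)))$;
3. any given $X\subset S^{d-1}$, with $m=O(\varepsilon^{-2}(w(X)^2+\log(1/\delta)))$.

There is no restriction on $N$, $s$, $X$ or $\varepsilon$. This settles the fast JL problem and its RIP analogue, and removes all logarithmic losses for general sets.

From now on, constants may depend on $\nu$. Let $P_S$ denote restriction to the coordinates in $S$.

**Theorem 2.** Let $d\geq 2$, $m\le d$ and $T\ge Cd\log d$. Let $Q_T$ be Kac's walk in dimension $d$, and let $S$ be an independent uniformly random $m$-subset of $[d]$. Then $A=\sqrt{d/m}\,P_SQ_T$ satisfies (G) with probability at least $1-2e^{-p}-e^{-cT/d}$. For the classical walk one may take $S=\{1,\dots,m\}$.

The order $d\log d$ is optimal. After $\frac14d\log d$ steps, with high probability some coordinate $i$ is untouched, so $\|Ae_i\|\in\{0,\sqrt{d/m}\}$. This violates (G) for $X=\{e_1,\dots,e_d\}$ when $\log d\ll m\le d/2$.

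Both theorems rest on an uncertainty principle that holds up to supports of linear size. Fix $\alpha=1/416$.

**Theorem 3.** There are constants $C,C_0$ such that the following holds for Kac's walk in dimension $n\ge2$ and every $t\ge Cn\log n$. With probability at least $1-n^{-2}$, simultaneously for all $k\le n$, every $k\times k$ submatrix of $Q_t$ has operator norm at most $C_0(k/n)^\alpha$.

Our constants are very large, and we have not tried to optimize them.

### Method

Plan and Vershynin [PV] proved (G) for matrices whose columns are independent, subgaussian, and of *exactly* unit norm. Exact normalization cancels the diagonal of $\|Ax\|^2-\|x\|^2$. Decoupling then bounds the moment generating function of the remainder in terms of itself. The argument uses only one-dimensional marginals and needs no independence inside a column.

We apply this idea to *orthogonal blocks* in place of unit columns (Section 3). It reduces Theorem 1 to finding a fast random $U\in O(m)$ for which each $\langle Ux,y\rangle$ is subgaussian at scale $m^{-1/2}$. Section 4 builds such a $U$ from any matrix satisfying the conclusion of Theorem 3. Section 5 proves Theorem 3, and Section 6 combines the pieces.

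## 2. Notation and tools

A *sign matrix* is a diagonal matrix with entries $\pm1$. Unless stated otherwise, $D,D',D_0,D_1,\dots$ are uniformly random sign matrices, independent of each other and of everything else.

For real $1\le r,s\le n$, a vector $y\in\mathbb R^n$ and $W\in O(n)$, put
$$
\|y\|_{(r)}=\max_{|I|\le r}\|P_Iy\|,\qquad 
\rho_{r,s}(W)=\max\{\|Wx\|_{(r)}:\ \|x\|=1,\ |\operatorname{supp}x|\le s\}.
$$
Then $\rho_{r,s}(W^{\mathsf T})=\rho_{s,r}(W)$, and $\rho_{r,s}$ is unchanged when $W$ is multiplied on either side by a sign matrix. Call $W$ **spreading** if $\rho_{k,k}(W)\le C_0(k/n)^\alpha$ for all $k\in[n]$.

Call a random $U\in O(n)$ **$\kappa$-subgaussian** if
$$
\mathbb E\,e^{\langle Ux,y\rangle}\le\exp\big(\kappa^2\|x\|^2\|y\|^2/(2n)\big)\qquad\text{for all }x,y\in\mathbb R^n .
$$
This forces $\mathbb EU=0$. The property is preserved when $U$ is multiplied on either side by orthogonal matrices independent of $U$.

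We use the following known results.

**(T1) Hoeffding's inequality.** For fixed $y,z$, we have $|\langle Dy,z\rangle|\le(2p\sum_i y_i^2z_i^2)^{1/2}$ with probability at least $1-2e^{-p}$.

**(T2) Nets.** Put $\eta(s)=s\log(5en/s)$. This function is increasing on $[1,n]$, and $\eta(s)\geq s$. There is a set $\mathcal N_s$ of at most $e^{\eta(s)}$ unit $s$-sparse vectors such that the maximum of any seminorm over all unit $s$-sparse vectors is at most twice its maximum over $\mathcal N_s$. (Take a $1/2$-net on each support.)

**(T3) Talagrand's comparison inequality** [V, §8.6]. Suppose $Z_0=0$ and $\|Z_x-Z_y\|_{\psi_2}\le M\|x-y\|$ for all $x,y\in\mathbb R^d$. Then $\sup_X|Z_x|\le CM(w(X)+\sqrt p\operatorname{rad}(X))$ with probability at least $1-2e^{-p}$.

**(T4) The Rudelson–Vershynin lemma** ([RV]; see [FR, Lemma 12.36]). Let $n\geq2$, let $z_1,\dots,z_n\in\mathbb R^{2n}$ satisfy $\|z_i\|_\infty\le\mu$, and let $\epsilon_i$ be independent random signs. Then
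$$
\mathbb E\max_{|I|\le k}\Big\|\sum_i\epsilon_i(P_Iz_i)(P_Iz_i)^{\mathsf T}\Big\|\le C\mu\sqrt k\,\log^2n\,\Big\|\sum_iz_iz_i^{\mathsf T}\Big\|^{1/2}.
$$

**(T5) Convex concentration** (Talagrand). For $p\ge1$, a convex $M$-Lipschitz function of independent random signs exceeds its mean by more than $CM\sqrt p$ with probability at most $e^{-p}$.

**(T6) Bonami's inequality.** A polynomial $Y$ of degree two in independent random signs satisfies $\|Y\|_{L^p}\le p\|Y\|_{L^2}$ for $p\ge2$.

## 3. From subgaussian rotations to embeddings

In this section constants depend only on $\kappa$. For a random matrix $A$ with $m$ rows, put
$$\Delta(x,y)=\langle Ax,Ay\rangle-\langle x,y\rangle .$$
We verify the following condition for two models:
$$
\mathbb E\,e^{\lambda\Delta(x,y)}\le e^{C\lambda^2/m}\qquad\text{for all unit }x,y\text{ and all }|\lambda|\le cm. \tag{1}
$$
The first lemma follows [LMPV, PV].

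**Lemma 4.** If (1) holds, then (G) holds with probability at least $1-2e^{-p}$.

*Proof.* Put $Z_x=\|Ax\|-\|x\|$ and let $\varepsilon>0$. By Chernoff's bound, for fixed vectors each of the inequalities
$$
|\Delta(x,y)|\le\max(\varepsilon,\varepsilon^2)\|x\|\|y\|,\qquad |Z_x|\le\varepsilon\|x\|
$$
fails with probability at most $2e^{-cm\varepsilon^2}$. The second follows from the first with $y=x$.

Fix $x\neq y$. We have the identity
$$
(\|Ax\|+\|Ay\|)(Z_x-Z_y)=\Delta(x+y,x-y)-(Z_x+Z_y)(\|x\|-\|y\|).
$$
Suppose $\varepsilon\le1/2$. With probability at least $1-6e^{-cm\varepsilon^2}$, the right side has absolute value at most $2\varepsilon(\|x\|+\|y\|)\|x-y\|$, and $\|Ax\|+\|Ay\|\ge(\|x\|+\|y\|)/2$. Then $|Z_x-Z_y|\le4\varepsilon\|x-y\|$.

Suppose $\varepsilon>1/2$. With probability at least $1-2e^{-cm\varepsilon^2}$,
$$|Z_x-Z_y|\le\|A(x-y)\|+\|x-y\|\le(2+\varepsilon)\|x-y\|\le5\varepsilon\|x-y\|.$$
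Hence $\|Z_x-Z_y\|_{\psi_2}\le C\|x-y\|/\sqrt m$, and (T3) applies. ∎

The next proposition is the Plan–Vershynin recursion for orthogonal blocks.

**Proposition 5.** If $U_1,\dots,U_b\in O(m)$ are independent and $\kappa$-subgaussian, then $A=[U_1|\cdots|U_b]$ satisfies (1).

*Proof.* Split unit vectors $x,y\in\mathbb R^{bm}$ into blocks $x_i,y_i\in\mathbb R^m$. Since $U_i^{\mathsf T}U_i$ is the identity, the diagonal terms cancel exactly:
$$
\Delta(x,y)=\sum_{i\ne j}\langle U_ix_i,U_jy_j\rangle
=4\,\mathbb E_I\Big\langle\sum_{i\in I}U_ix_i,\ \sum_{j\notin I}U_jy_j\Big\rangle ,
$$
where $I$ is a uniformly random subset of $[b]$.

Put $\mu=8\kappa^2\lambda^2/m$ and $\phi(\lambda)=\mathbb Ee^{\lambda\Delta(x,x)}$. Apply Jensen's inequality in $I$ and integrate out the $U_j$ with $j\notin I$. This gives
$$
\mathbb Ee^{\lambda\Delta(x,y)}\le\mathbb E\exp\Big(\mu\Big\|\sum_{i\in I}U_ix_i\Big\|^2\Big)\le\mathbb Ee^{\mu\|Ax\|^2}=e^\mu\phi(\mu).\tag{2}
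$$
The second inequality is again Jensen's, since the omitted summands are independent and centered.

The variable $\Delta(x,x)$ is bounded and centered, so $1\le\phi<\infty$. Let $0<\lambda\le\lambda_0:=m/(16\kappa^2)$. Then $\mu\le\lambda/2$, so $\phi(\mu)\le\phi(\lambda)^{\mu/\lambda}\le\phi(\lambda)^{1/2}$. Taking $y=x$ in (2) yields $\phi(\lambda)\le e^{2\mu}\le e^\lambda$.

Now let $y$ be any unit vector and $|\lambda|\le\lambda_0$. Then $0\le\mu\le\lambda_0$, so $\phi(\mu)\le e^\mu$. Thus (2) is at most $e^{2\mu}$, which is (1). ∎

Exact orthogonality and subgaussian marginals also suffice for coordinate sampling.

**Proposition 6.** Let $U\in O(d)$ be $\kappa$-subgaussian, and let $S$ be an independent uniformly random $m$-subset of $[d]$. Then $A=\sqrt{d/m}\,P_SU$ satisfies (1).

*Proof.* We may assume $m<d$. For unit $x,y$ put $a=Ux$, $b=Uy$ and $v_i=da_ib_i-\langle x,y\rangle$. Then
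$$\sum_{i=1}^d v_i=0,\qquad \Delta(x,y)=\frac1m\sum_{i\in S}v_i .$$

We first pass to independent sampling. Order $[d]$ uniformly at random. Let $S$ consist of the first $m$ elements and $S'$ of the first $M$, where $M\sim\operatorname{Bin}(d,m/d)$ is independent. The indicators $\chi_i$ of $S'$ are independent with mean $m/d$. Since $\sum_i v_i=0$,
$$
\mathbb E\Big[\sum_{i\in S'}v_i\,\Big|\,S,U\Big]=\xi\sum_{i\in S}v_i,\qquad \xi=\mathbb E\min\Big(\frac Mm,\frac{d-M}{d-m}\Big).
$$
Let $\sigma^2=m(d-m)/d\ge1/2$ be the variance of $M$. Then
$$\xi=1-\frac{\mathbb E|M-m|}{2\sigma^2}\ge1-\frac1{2\sigma}\ge\frac14 .$$
Put $s=\lambda/(\xi m)$. Jensen's inequality and the bound $e^z\le1+z+z^2e^{|z|}$ give
$$
\mathbb Ee^{\lambda\Delta(x,y)}\le\mathbb E\exp\Big(s\sum_i\big(\chi_i-\tfrac md\big)v_i\Big)\le\mathbb E\prod_i\Big(1+\frac md s^2v_i^2e^{|sv_i|}\Big).\tag{3}
$$

Let $\zeta=1/(4\kappa^2)$ and $I\subset[d]$, and let $g$ be an independent standard Gaussian vector in $\mathbb R^I$. Then
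$$
\mathbb Ee^{\zeta d\|P_Ia\|^2}=\mathbb Ee^{\sqrt{2\zeta d}\,\langle P_Ia,g\rangle}\le\mathbb Ee^{\|g\|^2/4}=2^{|I|/2}.
$$
The same holds for $b$. With $q_i=d(a_i^2+b_i^2)/2$, Cauchy–Schwarz gives $\mathbb E\prod_{i\in I}e^{\zeta q_i}\le2^{|I|/2}$.

Since $|v_i|\le1+q_i$, we have $v_i^2e^{|sv_i|}\le Ce^{\zeta q_i}$ whenever $|s|\le\zeta/2$. Expanding the product therefore bounds (3) by
$$\sum_{I\subset[d]}\Big(C\sqrt2\,\frac md s^2\Big)^{|I|}\le e^{C\sqrt2\,ms^2}.$$
Since $|s|\le4|\lambda|/m$, this proves (1). ∎

## 4. From spreading matrices to subgaussian rotations

Let $J=2/\alpha+1$ and $q=2J$. These are absolute constants.

**Proposition 7.** If $W_1,\dots,W_q\in O(n)$ are fixed spreading matrices, then
$$U=D_qW_qD_{q-1}\cdots D_1W_1D_0$$
is $\kappa$-subgaussian, where $\kappa$ depends only on $C_0$.

The proof uses two familiar devices: separating large from small coordinates [AL2, KW], and measuring flatness in $\ell_4$ [AL1].

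*Proof.* Let $V=W_JD_{J-1}\cdots W_1D_0$, and let $x,y$ be unit vectors.

*Step 1: for all $p\ge1$,*
$$
\mathbb P\big(|\langle Vx,y\rangle|>C(p/n)^{2/5}\big)\le2Je^{-p}.\tag{4}
$$
We may assume $p\le n$. Put $k=\lceil n(p/n)^{1/5}\rceil$. Starting from $x_0=x$, write $x_j=h_j+f_j$, where $h_j$ keeps the $k$ largest coordinates in absolute value, and set $x_{j+1}=W_{j+1}D_jh_j$. Then
$$
Vx=x_J+\sum_{j=0}^{J-1}W_JD_{J-1}\cdots W_{j+1}D_jf_j .
$$
Spreading gives $\|h_{j+1}\|\le C_0(k/n)^\alpha\|h_j\|$. Hence
$$\|x_J\|=\|h_{J-1}\|\le C(k/n)^2\le C(p/n)^{2/5}.$$

The vector $f_j$ depends only on $D_0,\dots,D_{j-1}$, and $\|f_j\|_\infty\le k^{-1/2}$. Condition on all sign matrices except $D_j$ and apply (T1). With probability at least $1-2e^{-p}$, the inner product of the $j$th summand with $y$ has absolute value at most $\sqrt{2p/k}\le\sqrt2(p/n)^{2/5}$. This proves (4).

*Step 2: $Vx$ is flat.* For each $k\in[n]$, apply (4) with parameter $2\eta(k)$ to all $y\in\mathcal N_k$. Note that $(\eta(k)/n)^{2/5}\le C(k/n)^{1/3}$. So $\|Vx\|_{(k)}\le C(k/n)^{1/3}$ except with probability $2Je^{-k}$.

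Fix an integer $p\in[n]$. Summing over $k\geq p$, we get with probability at least $1-Ce^{-p}$ that
$$
\|Vx\|_{(k)}\le C(k/n)^{1/3}\qquad\text{for all }p\le k\le n.\tag{5}
$$
On this event, for $k\ge p$, the $k$th largest coordinate of $Vx$ has absolute value at most $Cn^{-1/3}k^{-1/6}$. The sum of the fourth powers of all but the $p$ largest coordinates is thus at most
$$
Cn^{-4/3}\sum_{k\le n}k^{-2/3}\le C/n.\tag{6}
$$

*Step 3: use flatness on both sides.* Write $U=V'^{\mathsf T}D_JV$, where $V'=W_{J+1}^{\mathsf T}D_{J+1}\cdots W_q^{\mathsf T}D_q$. Transposes of spreading matrices are spreading. So with probability at least $1-Ce^{-p}$, both $a=Vx$ and $b=V'y$ satisfy (5) and (6).

Let $I$ be the union of the positions of the $p$ largest coordinates of $a$ and of $b$. By Cauchy–Schwarz,
$$
\sum_{i\in I}|a_ib_i|\le C(p/n)^{2/3},\qquad\sum_{i\notin I}a_i^2b_i^2\le C/n .
$$
Now $\langle Ux,y\rangle=\langle D_Ja,b\rangle$, and $D_J$ is independent of $(a,b)$. Applying (T1) to the coordinates outside $I$ gives
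$$\mathbb P\big(|\langle Ux,y\rangle|>C\sqrt{p/n}\big)\le Ce^{-p}.$$
This is trivial for $p>n$, so it holds for all integers $p\ge1$. Since $\langle Ux,y\rangle$ is symmetric, the bound on its moment generating function follows. ∎

## 5. The uncertainty principle for Kac's walk

We now prove Theorem 3. Write $\Lambda=\log n$. We may assume that $n$ exceeds any fixed constant, because for bounded $n$ every orthogonal matrix is spreading once $C_0$ is large.

The tool (T4) handles supports of size up to $n/\Lambda^{12}$. To go further, we use the fact that keeping mass on about $k$ coordinates for $n\Lambda$ steps has probability roughly $e^{-k\Lambda}$. For $k\ge n/\Lambda^{13}$, a net of the $k$-sparse vectors has only $e^{O(k\log\Lambda)}$ elements. This gap lets us enlarge the supports by a factor $\sqrt\Lambda$ at the cost of $n\Lambda$ further steps. A bounded number of such rounds reaches linear size.

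### 5.1 Symmetries

Swapping $i$ and $j$ replaces $\theta$ by $-\theta$, so we may assume that $\nu$ is symmetric. Conjugating a plane rotation by a sign matrix changes at most the sign of its angle. Hence, for every fixed sign matrix $D$,
$$
DQ_tD\overset{d}{=}Q_t,\qquad Q_t^{\mathsf T}\overset d=Q_t.\tag{7}
$$
Consequently, if $V_1,\dots,V_r$ are independent Kac walks of any lengths, then
$$
D_rV_rD_{r-1}\cdots V_1D_0\overset d=(D_r\cdots D_0)\,V_r\cdots V_1.\tag{8}
$$
Indeed, with $E_j=D_j\cdots D_0$ and $V_j'=E_{j-1}V_jE_{j-1}$, the left side equals $E_rV_r'\cdots V_1'$. Now apply (7) conditionally on the signs. Such symmetries were also used in [J+].

### 5.2 Two hitting-time estimates

For a unit vector $x$, call $u_i=nx_i^2$ its *energies*, so that $\sum_i u_i=n$. For $0<\gamma\le1$ and $1\le L\le\infty$, put
$$F_{\gamma,L}(x)=\frac1n\sum_i\min(u_i,L)^{1+\gamma}.$$

**Lemma 8.** There are constants $B,c$ such that the following hold for every unit vector $x$ and integer $\tau\geq0$.

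**(i)** $\ \mathbb P\big(\|Q_tx\|_4^4>B/n\text{ for all }0\le t\le\tau\big)\le ne^{-c\tau/n}$.

**(ii)** If $\gamma=1/52$, $1\le L<\infty$ and $\tau\ge2nL^\gamma$, then
$$\mathbb P\big(F_{\gamma,L}(Q_tx)>B\text{ for all }0\le t\le\tau\big)\le\exp\big(-\tau/(2L^{1+\gamma})\big).$$

*Proof.* For general $\gamma,L$, write $F=F_{\gamma,L}$ and define
$$
\psi(u)=\int_0^u\min(s,L)^\gamma\,ds,\qquad\Psi(x)=\sum_i\psi(u_i),
$$
$$
G(u,v)=\psi(u+v)-\psi(u)-\psi(v)=\int_0^u\!\!\int_0^v\gamma(s+t)^{\gamma-1}\mathbf 1_{\{s+t<L\}}\,ds\,dt .
$$
The function $G$ is nonnegative and nondecreasing in each variable. Moreover,
$$
G(u,v)\le L^{1+\gamma},\qquad G(u,v)\le1+uv,\qquad G(u,u)\ge\tfrac\gamma4\min(u,L)^{1+\gamma}.\tag{9}
$$
For the first bound, integrate over the whole quadrant. For the second, assume $v\le u$. Since $\psi'$ is subadditive,
$$G(u,v)=\int_0^v\big(\psi'(u+s)-\psi'(s)\big)\,ds\le vu^\gamma\le(uv)^{(1+\gamma)/2}\le 1+uv.$$
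For the third, integrate over the square $[0,\min(u,L)/2]^2$.

Consider one step of the walk from a fixed unit vector. It replaces the energies $(u,v)=(u_i,u_j)$ of the chosen pair by $(u',v')$, with $u'+v'=u+v$. Thus $\Psi$ changes by $G_+-G_-$, where
$$G_+=G(u,v),\qquad G_-=G(u',v').$$
Since $\sum_iu_i^2\ge n$, we have $\mathbb E[uv]=(n^2-\sum_iu_i^2)/(n(n-1))\le1$. Hence
$$\mathbb EG_+\le2.\tag{10}$$

By the assumption on $\nu$, there is $b\in(0,1)$ such that $\min(|\cos\theta|,|\sin\theta|)\ge b$ with some probability $p_0>0$. Given $i$, Markov's inequality shows that $v\le4$ with probability at least $1/2$. If both events occur and $u\ge u_*:=16/b^2$, then
$$\min(\sqrt{u'},\sqrt{v'})\ge b\sqrt u-2\ge b\sqrt u/2 .$$
The coordinates with $u_i<u_*$ contribute at most $u_*^2$ to $F$. So (9) gives
$$\mathbb EG_-\ge\frac{p_0}2\cdot\frac\gamma4\cdot\Big(\frac{b^2}4\Big)^2(F-u_*^2).$$
In particular, for a constant $c_1\in(0,1)$,
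$$
\mathbb EG_-\ge c_1\gamma F\qquad\text{whenever }F\ge2u_*^2.\tag{11}
$$
Choose $B=\max(2u_*^2,\ 18\cdot52/c_1)$.

(i) Take $\gamma=1$ and $L=\infty$. Then $F=n\|x\|_4^4\le n$ and $\Psi=nF/2$. When $F>B$, (10) and (11) show that the expected change of $\Psi$ is at most $2-c_1F\le-c_1\Psi/n$. If $\mathcal E$ is the event in (i), iterating gives
$$\mathbb E[F(Q_\tau x)\mathbf 1_{\mathcal E}]\le n(1-c_1/n)^\tau .$$
Since $F\geq1$, the claim follows.

(ii) Put $H=L^{1+\gamma}$ and $z=(G_+-G_-)/H$. By (9), $|z|\le1$. Hence $e^z\le1+z+\frac34z^2$ and $z^2\le(G_++G_-)/H$. When $F>B$ we have $\mathbb EG_-\ge18$, so
$$
\mathbb Ee^z\le1+\frac{7\,\mathbb EG_+-\mathbb EG_-}{4H}\le e^{-1/H}.
$$
Let $\mathcal E$ be the event in (ii). Iterating, and using $0\le\Psi\le nL^\gamma\le\tau/2$, we obtain
$$
\mathbb P(\mathcal E)\le\mathbb E\big[e^{\Psi(Q_\tau x)/H}\mathbf 1_{\mathcal E}\big]\le e^{(\Psi(x)-\tau)/H}\le e^{-\tau/(2H)}.\qquad∎
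$$

### 5.3 Small supports

Sharper forms of the next lemma are known for uniform angles [J+] and for the $\pi/4$ variant [Ch]. We give a short proof for general $\nu$.

**Lemma 9.** For each $t\ge Cn\Lambda$, with probability at least $1-n^{-54}$, all entries of $Q_t$ have absolute value at most $C\Lambda/\sqrt n$.

*Proof.* Choose $\tau=O(n\Lambda)$ so that the bound in Lemma 8(i) is at most $n^{-57}$, and let $t\ge2\tau$. Fix an entry $(i,j)$. For $0\le a,b\le\tau$, write $Q_t=V_3V_2V_1$, where $V_1$ consists of the first $a$ steps and $V_3$ of the last $b$. Put $y=V_1e_j$ and $z=V_3^{\mathsf T}e_i$. The entry equals $\langle V_2y,z\rangle$.

Apply Lemma 8(i) forwards from time $0$ and backwards from time $t$. Except with probability $2n^{-57}$, some pair $(a,b)$ satisfies
$$\|y\|_4^4\le B/n,\qquad\|z\|_4^4\le B/n.\tag{12}$$

Now fix a deterministic pair $(a,b)$. Then $y,z,V_2$ are independent. By (7), $y$ has the same law as $DV_1De_j=\pm Dy$, and likewise for $z$. So the joint law of $\|y\|_4$, $\|z\|_4$ and $|\langle V_2y,z\rangle|$ is unchanged if we replace the inner product by $Y=\langle V_2Dy,D'z\rangle$. Conditionally on $y,z,V_2$ satisfying (12),
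$$
\mathbb EY^2=\sum_{k,l}(V_2)_{kl}^2z_k^2y_l^2\le\frac12\sum_{k,l}(V_2)_{kl}^2(z_k^4+y_l^4)\le B/n .
$$
By (T6) with $p=60\Lambda$ and Markov's inequality, $|Y|>ep\sqrt{B/n}$ has conditional probability at most $n^{-60}$.

There are at most $n^3$ pairs $(a,b)$. So each entry is too large with probability at most $3n^{-57}$. A union bound over the entries finishes the proof. ∎

**Lemma 10.** There is $t_*=O(n\Lambda)$ such that for each $t\ge t_*$ and each $1\le k\le n\Lambda^{-12}$,
$$\mathbb P\big(\rho_{k,k}(Q_t)>C(k/n)^{1/4}\big)\le n^{-53}.$$

*Proof.* Write $Q_t=V_2V_1$, with both factors long enough for Lemma 9. By (8), $\rho_{k,k}(Q_t)$ has the same law as $\rho_{k,k}(V_2DV_1)$. Condition on $V_1,V_2$ whose entries are at most $\mu=C\Lambda/\sqrt n$ in absolute value.

Let $a_i$ be the columns of $V_2$ and $b_i$ the rows of $V_1$, and put $z_i=(a_i,b_i)\in\mathbb R^{2n}$. Then $V_2DV_1=\sum_i\epsilon_ia_ib_i^{\mathsf T}$ is an off-diagonal block of $\sum_i\epsilon_iz_iz_i^{\mathsf T}$, and $\|\sum_iz_iz_i^{\mathsf T}\|=2$. By (T4), applied with $2k$,
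$$\mathbb E_D\,\rho_{k,k}(V_2DV_1)\le C\mu\sqrt k\,\Lambda^2 .$$

As a function of $(\epsilon_i)$, this quantity is convex and $\mu\sqrt k$-Lipschitz. Indeed, for unit $k$-sparse $x,y$,
$$\sum_i\langle a_i,y\rangle^2\langle b_i,x\rangle^2\le\mu^2k\,\|V_1x\|^2=\mu^2k.$$
By (T5), with conditional probability at least $1-n^{-54}$,
$$\rho_{k,k}(V_2DV_1)\le C\Lambda^3\sqrt{k/n}\le C(k/n)^{1/4}.$$
The total failure probability is at most $3n^{-54}$. ∎

### 5.4 Enlarging the supports

Let $\ell=\lceil n\Lambda\rceil$ and $\gamma=1/52$, so that $\alpha=\gamma/8$.

**Lemma 11.** Suppose $n\Lambda^{-13}\le k\le s\le r\le n$ and $s\le k\sqrt\Lambda$. Let $t_0\ge0$ and $t\ge t_0+\ell$. With probability at least $1-3e^{-k}$,
$$
\rho_{r,s}(Q_t)\le2\max_{t_0\le\sigma\le t_0+\ell}\rho_{k,s}(Q_\sigma)+C(r/n)^\alpha .
$$

*Proof.* Put $L=n/k\le\Lambda^{13}$, so that $L^\gamma\le\Lambda^{1/4}$. For $x\in\mathcal N_s$, define the stopping time
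$$\sigma_x=\min\{\sigma\ge t_0:F_{\gamma,L}(Q_\sigma x)\le B\}.$$
Lemma 8(ii), started at time $t_0$, and (T2) give
$$
\mathbb P(\sigma_x>t_0+\ell)\le\exp(-k\Lambda^{3/4}/2),\qquad
|\mathcal N_s|\le\exp\big(k\sqrt\Lambda\,\log(5e\Lambda^{13})\big).
$$
Since $n$ is large, with probability at least $1-e^{-k}$ we have $\sigma_x\le t_0+\ell$ for every $x\in\mathcal N_s$.

Fix $x\in\mathcal N_s$. Condition on the walk up to time $\sigma=\sigma_x$, on the event $\sigma\le t_0+\ell$. Put $M=(n/r)^{1/4}$, and split $Q_\sigma x=z_1+z_2+z_3$ according to the energies $u_i$ of its coordinates.

- The part $z_1$ has $u_i>L$. It has at most $k$ nonzero coordinates, so $\|z_1\|\le\rho_{k,s}(Q_\sigma)$.
- The part $z_2$ has $M<u_i\le L$. Thus $\|z_2\|^2\le M^{-\gamma}F_{\gamma,L}(Q_\sigma x)$, and $\|z_2\|\le\sqrt B\,(r/n)^\alpha$.
- The remaining part satisfies $\|z_3\|_\infty\le\sqrt{M/n}$.

Conditionally, $V=Q_tQ_\sigma^{\mathsf T}$ is a fresh Kac walk of length $t-\sigma$. By (7), $\|Vz_3\|_{(r)}$ has the same law as $\|VDz_3\|_{(r)}$. Apply (T1) with $p=3\eta(r)$ to $\langle Dz_3,V^{\mathsf T}y\rangle$ for each $y\in\mathcal N_r$. Except with probability $2e^{-2\eta(r)}$,
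$$
\|Vz_3\|_{(r)}\le2\sqrt{6\eta(r)M/n}\le C(r/n)^{1/8},
$$
where we used $\eta(r)/n\le C(r/n)^{1/2}$. In that case
$$
\|Q_tx\|_{(r)}\le\|z_1\|+\|z_2\|+\|Vz_3\|_{(r)}\le\rho_{k,s}(Q_\sigma)+C(r/n)^\alpha .
$$
The union bound over $x\in\mathcal N_s$ costs $2e^{\eta(s)-2\eta(r)}\le2e^{-k}$. Finally, apply (T2) to the seminorm $x\mapsto\|Q_tx\|_{(r)}$. ∎

### 5.5 Proof of Theorem 3

It suffices to show, for each $r\in[n]$ and each $t\ge t_*+25\ell$, that
$$\mathbb P\big(\rho_{r,r}(Q_t)>C(r/n)^\alpha\big)\le n^{-3}.\tag{13}$$
For $r\le n\Lambda^{-12}$ this follows from Lemma 10.

Otherwise, put $s_0=s_1=r$ and $s_{j+1}=s_j/\sqrt\Lambda$ for $j\ge1$. Let $h$ be the first index with $s_h\le n\Lambda^{-12}$. Then $2\le h\le25$ and $s_{h+1}\ge n\Lambda^{-13}$. Define
$$Y_j(t)=\rho_{s_j,s_{j+1}}(Q_t),\qquad 0\le j\le h.$$

We prove by induction on $i=0,\dots,h$ that, for constants $K_i$,
$$
\mathbb P\big(Y_{h-i}(t)>K_i(r/n)^\alpha\big)\le n^{-53+2i}\qquad\text{for each }t\ge t_*+i\ell.\tag{14}
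$$
For $i=0$ this follows from Lemma 10, because $Y_h(t)\le\rho_{s_h,s_h}(Q_t)$.

Let $i\ge1$ and $j=h-i$. Apply Lemma 11 with $(s_j,s_{j+1},s_{j+2})$ in place of $(r,s,k)$, and with $t_0=t_*+(i-1)\ell$. For each fixed $\sigma$, the quantity
$$\rho_{s_{j+2},s_{j+1}}(Q_\sigma)=\rho_{s_{j+1},s_{j+2}}(Q_\sigma^{\mathsf T})$$
has the same law as $Y_{j+1}(\sigma)$, by (7). Use the induction hypothesis for each of the $\ell+1$ values of $\sigma$. Since $s_j\le r$, we get $Y_j(t)\le(2K_{i-1}+C)(r/n)^\alpha$, except with probability at most
$$(\ell+1)\,n^{-53+2(i-1)}+3\exp(-n\Lambda^{-13})\le n^{-53+2i}.$$
This proves (14). Taking $i=h\le25$ gives (13), and a union bound over $r$ completes the proof. ∎

## 6. Proofs of Theorems 1 and 2

Enlarge $C_0$ so that every orthogonal matrix of dimension $n\le q$ is spreading.

**Lemma 12.** Let $n\ge2$ and $T\ge Cn\log n$. One can cut Kac's walk $Q_T$ at deterministic times into $O(T/n)$ segments $V_1,\dots,V_k$ with the following property. With probability at least $1-e^{-cT/n}$ over the segments, the matrix
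$$U=D_kV_kD_{k-1}\cdots V_1D_0\tag{15}$$
is $\kappa$-subgaussian conditionally on the segments.

*Proof.* Let $t=O(n\log n)$ be a length for which Theorem 3 applies, and put $r=\lfloor T/(qt)\rfloor\ge1$. Cut the walk into $r$ groups, each consisting of $q$ consecutive segments of length at least $t$.

A given group contains a non-spreading segment with probability at most $1/n$. Indeed, this probability is zero for $n\le q$ and at most $q/n^2$ otherwise. By independence, some group consists entirely of spreading segments, except with probability $n^{-r}\le e^{-cT/n}$.

Proposition 7 applies to that group together with its $q+1$ sign matrices. Conditionally on the segments, the remaining factors of $U$ are orthogonal and independent of those signs. So $U$ is $\kappa$-subgaussian. ∎

**Proof of Theorem 1.** Take $\nu$ to be the point mass at $\pi/4$. Pad the input with zeros to dimension $bm$, where $b=\lceil d/m\rceil$. This changes neither $w(X)$ nor $\operatorname{rad}(X)$. If $m=1$, apply Proposition 5 and Lemma 4 with independent random signs as the blocks. Assume now that $m\ge2$.

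(a) By Theorem 3, there is a spreading $W\in O(m)$ that is a product of $O(m\log m)$ plane rotations. Fix it. Let $U_1,\dots,U_b$ be independent copies of $D_qWD_{q-1}\cdots WD_0$, and put
$$A=[U_1|\cdots|U_b].$$
Proposition 7, Proposition 5 and Lemma 4 give (G). Computing $Ax=\sum_iU_ix_i$ takes $O(bm\log m)=O(d\log m)$ operations.

(b) Sample one Kac walk in dimension $m$, of length $T=\lceil C\,m\log(m/\beta)\rceil$. Define every block $U_i$ by (15), using the same segments but fresh signs. With probability at least $1-\beta$ over the segments, the blocks are conditionally independent and $\kappa$-subgaussian. Conclude as in (a). Sampling and multiplication each cost $O(bT)=O(d\log(m/\beta))$. ∎

**Proof of Theorem 2.** Take $U$ from Lemma 12 with $n=d$. By Proposition 6 and Lemma 4, $\sqrt{d/m}\,P_SU$ satisfies (G) with probability at least $1-2e^{-p}-e^{-cT/d}$. By (8), $U$ has the law of $Q_T$ multiplied on the left by a sign matrix. So the processes $(\|P_SUx\|)_x$ and $(\|P_SQ_Tx\|)_x$ have the same law. This proves the first assertion.

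For the classical walk we use the permutation-invariance lemma of [J+, §2.2]. Let $\Sigma$ be a uniformly random signed permutation matrix of determinant one, and let $E$ be a uniformly random sign matrix of determinant one, independent of each other and of $Q_T$. That lemma implies that, for $d\ge10$ and $T\ge Cd\log d$, the laws of $Q_T$ and $\Sigma Q_TE$ are within $e^{-cT/d}$ in total variation.

By (7), $\Sigma Q_TE$ has the law of $\Sigma EQ_T$. Moreover, $\|P_{[m]}\Sigma EQ_Tx\|=\|P_SQ_Tx\|$ for all $x$, where $S$ is a uniformly random $m$-set independent of $Q_T$. The second assertion follows after adjusting constants. For $d<10$ it is trivial for large $K$, since $\|A\|\le3$. ∎
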